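\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[The fractional Gelfand problem in the ball]{Fractional Laplacian: Gelfand problem and uniqueness in the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that the bounded solutions of the fractional Gelfand problem in a ball form a single curve, parametrized by the value at the center, for every positive, convex and nondecreasing nonlinearity. For the exponential we obtain the Joseph--Lundgren alternative between infinite multiplicity and uniqueness, with the exact threshold. Uniqueness for the fractional Lane--Emden problem in a ball also follows.

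\vskip 1\baselineskip

\noindent{\sc R\'esum\'e.}
Nous montrons que les solutions born\'ees du probl\`eme de Gelfand fractionnaire dans une boule forment une seule courbe, param\'etr\'ee par la valeur au centre. Pour l'exponentielle, nous obtenons l'alternative de Joseph--Lundgren avec le seuil exact. L'unicit\'e pour le probl\`eme de Lane--Emden fractionnaire dans une boule en d\'ecoule aussi.
\end{abstract}

\section{Introduction}

Fix $n\geq1$ and $s\in(0,1)$, and denote by $B$ the unit ball of $\R^n$. We study the pairs $(\lambda,u)$, with $\lambda>0$, that solve
\begin{equation}\label{eq}
\left\{\begin{array}{rcll}(-\Delta)^su&=&\lambda f(u)&\textrm{ in }B\\ u&=&0&\textrm{ in }\R^n\backslash B,\end{array}\right.
\end{equation}
where $(-\Delta)^s$ has symbol $|\xi|^{2s}$. By a solution we mean a bounded weak solution $u\in H^s(\R^n)$ that is positive in $B$.

For $s=1$ solutions are radial \cite{GNN}, so the problem reduces to an ODE and $u(0)$ determines both $\lambda$ and $u$. In this way Joseph and Lundgren \cite{JL} described all solutions for $f(u)=e^u$. If $3\leq n\leq9$ there are infinitely many for one value of $\lambda$, while if $n\geq10$ there is at most one for each $\lambda$.

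For $s<1$ there is no initial value problem. The stable solutions have been much studied \cite{RS3,R}, and Xiao \cite{X} recently proved their regularity in the optimal range of dimensions. To our knowledge, the structure of the set of \emph{all} solutions has remained open. Our first result settles it.

\begin{thm}\label{curve}
Let $f\in C^1([0,\infty))$ be convex, nondecreasing, and positive in $(0,\infty)$. Then, for every $\alpha>0$, problem \eqref{eq} has at most one solution $(\lambda,u)$ with $u(0)=\alpha$.

If $f(0)>0$, there is exactly one, $(\lambda(\alpha),u_\alpha)$, and it is a $C^1$ function of $\alpha\in(0,\infty)$ with values in $\R\times C(\overline B)$.
\end{thm}

In particular there are no isolated branches and no secondary bifurcations. To describe the curve for the exponential we use, for $n>2s$, the constants
\[\Lambda=4^s\,\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}2)},\qquad H=4^s\,\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.\]
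The first satisfies $(-\Delta)^s\log|x|^{-2s}=\Lambda|x|^{-2s}$; see \cite{R}. The second is the best constant in Hardy's inequality, also among radial functions \cite{H}.

\begin{thm}\label{gelfand}
Let $n>2s$ and $f(u)=e^u$. Set $\lambda^*=\sup_\alpha\lambda(\alpha)$, which is finite.
\begin{itemize}
\item[(a)] If $\Lambda>H$, then the radial Morse index of $u_\alpha$ tends to infinity as $\alpha\to\infty$, and $\lambda'(\alpha)$ changes sign infinitely many times. Moreover, there is a value of $\lambda$ for which \eqref{eq} has infinitely many solutions.
\item[(b)] If $\Lambda\leq H$, then $\lambda'(\alpha)>0$ for all $\alpha$. Thus \eqref{eq} has exactly one solution for each $\lambda\in(0,\lambda^*)$, and none for $\lambda\geq\lambda^*$.
\end{itemize}
\end{thm}

Case (a) includes $2s<n\leq7$, and case (b) includes $n\geq10$; for $n=8,9$ the case depends on $s$ \cite{R}. For $s=1$ the condition $\Lambda>H$ reads $n<10$. We do not decide whether $\lambda(\alpha)$ converges in case (a), and we do not count the solutions when $n=1\leq2s$.

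For pure powers, Theorem \ref{curve} gives the following.

\begin{cor}\label{LE}
For every $n\geq1$, $s\in(0,1)$ and $p>1$, the problem $(-\Delta)^su=u^p$ in $B$, $u=0$ in $\R^n\backslash B$, has at most one bounded positive solution.
\end{cor}

The earlier uniqueness results we are aware of concern dimension one \cite{FW1}, ground states \cite{FW2}, and asymptotic ranges of the parameters \cite{DIS,DMIS}.

We also prove a Hopf lemma for solutions that change sign. Call $V$ \emph{admissible} if it is continuous in $\overline B$, nonnegative, radial, and nonincreasing in $|x|$. Let $\delta(x)=1-|x|$.

\begin{thm}\label{hopf}
Let $V\not\equiv0$ be admissible, and let $0<t_1\leq t_2\leq\cdots$ be the eigenvalues of
\[(-\Delta)^sw=tVw\ \textrm{ in }B,\qquad w=0\ \textrm{ in }\R^n\backslash B,\]
in the class of radial functions. Each $t_k$ is simple and has an eigenfunction with $w_k(0)=1$. For this eigenfunction,
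\[(-1)^{k-1}\,\frac{w_k}{\delta^s}>0\quad\textrm{on }\partial B.\]
\end{thm}

Simplicity and $w_k(0)\neq0$ go back to Frank, Lenzmann and Silvestre \cite{FLS}. Cases of the boundary inequality, notably for the second eigenfunction, are due to Fall and Weth \cite{FW1,FW2}.

\section{Proofs}

The starting point is the idea by which Ros-Oton and Serra \cite{RS1} found the fractional Pohozaev identity. One differentiates the dilations $u(\tau x)$ at $\tau=1$, and the singularity of $x\cdot\nabla u$ on the boundary produces the local term $u/\delta^s$. We use this to trade a variation of $\lambda$ for a solution of the homogeneous linearized equation that blows up like $\delta^{s-1}$.

The main step is to show that such a solution cannot vanish at the origin. For solutions of finite energy this follows from the monotonicity formula of \cite{FLS}, which builds on \cite{CSi}. Our solutions have infinite energy. We therefore write the Green operator as a positive combination of second order resolvents, and apply a monotonicity argument of the same type to each of them. The singular part becomes an additive constant, which that argument does not see.

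\subsection{Notation and known facts}

Write $r=|x|$, $\rho(x)=1-|x|^2$, and $[\xi]=\|(-\Delta)^{s/2}\xi\|_{L^2(\R^n)}$. Let $X$ be the space of radial functions in $C(\overline B)$, viewed also as functions of $r$. The Green function of $B$ is \cite{BGR,B}
\begin{equation}\label{green}
\begin{split}
G(x,y)&=\kappa\,|x-y|^{2s-n}\int_0^{\rho(x)\rho(y)/|x-y|^2}\frac{t^{s-1}}{(1+t)^{n/2}}\,dt\\
&=\kappa\,\rho(x)^s\rho(y)^s\int_0^1\sigma^{s-1}D^{-n/2}\,d\sigma,
\end{split}
\end{equation}
where
\[D=|x-y|^2+\sigma\rho(x)\rho(y),\qquad \kappa=\frac{\Gamma(n/2)}{4^s\pi^{n/2}\Gamma(s)^2}.\]
We write $G[F]$ for the associated operator. One has $G[1]=\gamma\rho^s$ for a constant $\gamma>0$, and \eqref{green} gives $G(x,y)\geq c\rho(x)^s\rho(y)^s$.

By \cite{RS2}, the norms of $G[F]$ in $C^s(\R^n)$ and of $G[F]/\rho^s$ in some $C^\beta(\overline B)$, $\beta>0$, are bounded by $C\|F\|_{L^\infty}$. If $F$ is bounded and radial, the boundary value of $G[F]/\rho^s$ is
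\[a[F]=\frac\kappa s\int_B\rho^{s-1}F\,dx.\]
For compactly supported $F$ this follows from \eqref{green}, since $\rho(y)|e-y|^{-n}$ has mean $1$ over $e\in\partial B$. The general case follows by approximation.

Solutions of \eqref{eq} are the positive continuous solutions of $u=\lambda G[f(u)]$. They are $C^1$ in $B$, with $|\nabla u|\leq C\rho^{s-1}$ \cite{RS2}. They are radial and decreasing, by the moving plane method \cite{JW}. Hence, under the hypotheses of Theorem \ref{curve}, the potential $V=\lambda f'(u)$ is admissible.

\subsection{Dilations}

The next lemma is a pointwise form of the Pohozaev identity. Related formulas for Green functions appear in \cite{DS}.

\begin{lem}\label{dil}
Let $F\in X\cap C^1(B)$ satisfy $|\nabla F|\leq C\rho^{s-1}$, and let $u=G[F]$. Then
\[x\cdot\nabla u=G[x\cdot\nabla F]+2su-2s\,a[F]\,\rho^{s-1}\quad\textrm{in }B.\]
\end{lem}

\begin{proof}
Assume first that $F$ has compact support in $B$. Let $G_R(x,y)=R^{2s-n}G(x/R,y/R)$, so that
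\[u(\tau x)=\tau^{2s}\int G_{1/\tau}(x,y)F(\tau y)\,dy.\]
The function $G_R$ is given by the first line of \eqref{green} with upper limit $(R^2-|x|^2)(R^2-|y|^2)/(R^2|x-y|^2)$. Thus $\partial_RG_R$ is locally bounded, and
\[\partial_RG_R(x,y)\big|_{R=1}=2\kappa\,\rho(x)^{s-1}\rho(y)^{s-1}\frac{1-|x|^2|y|^2}{(1-2x\cdot y+|x|^2|y|^2)^{n/2}}.\]
The last factor is a Poisson kernel, with mean $1$ on each sphere $|y|=\rm const$. Differentiating at $\tau=1$ gives the formula.

In general, apply it to $\chi_jF$, where $\chi_j$ is a radial cutoff equal to $0$ for $\rho<1/j$ and to $1$ for $\rho>2/j$, with $|\nabla\chi_j|\leq Cj$. By \eqref{green}, $G[|\nabla\chi_j|]=O(j^{-s})$ locally uniformly in $B$. So we may let $j\to\infty$.
\end{proof}

\subsection{A series for the Green operator}

For $\varepsilon\in(0,1)$, let $X_\varepsilon$ consist of those $h\in X$ with $\|h\|_\varepsilon=\sup_B|h|/\rho^\varepsilon<\infty$. Let $\mu_k=4k(k+1)$ for $k\geq0$. We have
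\[-\rho^2\Delta\rho^\varepsilon=\bigl(2n\varepsilon\rho+4\varepsilon(1-\varepsilon)r^2\bigr)\rho^\varepsilon\geq c\rho^\varepsilon.\]
By exhaustion and the maximum principle, for $h\in X_\varepsilon$ there is a unique $v=R_kh\in X\cap C^2(B)$ with
\begin{equation}\label{mode}
-\rho^2\Delta v+\mu_kv=h\ \textrm{ in }B,\qquad v=0\ \textrm{ on }\partial B.
\end{equation}
It satisfies
\begin{equation}\label{modeest}
\|v\|_\varepsilon\leq\frac{C\|h\|_\varepsilon}{1+\mu_k},\qquad |v'(r)|\leq Cr\rho^{\varepsilon-1}\|h\|_\varepsilon,
\end{equation}
where the second bound follows by integrating \eqref{mode}. Up to conjugation, the $R_k$ are resolvents of the Laplacian of hyperbolic space.

\begin{lem}\label{series}
For $h\in X_\varepsilon$,
\[\rho^{1-s}G[\rho^{-1-s}h]=\sum_{k\geq0}c_kR_kh,\qquad c_k=\frac{4^{1-s}}{\Gamma(s)^2}(2k+1)\frac{(1-s)_k}{(s)_{k+1}},\]
where $(x)_k=x(x+1)\cdots(x+k-1)$. Here $c_k>0$ and $c_k=O(k^{1-2s})$, so the series converges in operator norm on $X_\varepsilon$.
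\end{lem}

\begin{proof}
Let first $h\in C_c^\infty(B)$ be radial. For $0<\sigma\leq1$ set
\[\Psi(x,\sigma)=\frac{\Gamma(n/2)}{4\pi^{n/2}}\int_B\frac{\rho(x)}{\rho(y)}D^{-n/2}h(y)\,dy.\]
Then $|\Psi|\leq C\rho(x)(1+|\log\sigma|)$, and \eqref{green} gives
\begin{equation}\label{TPsi}
\rho^{1-s}G[\rho^{-1-s}h]=\frac{4^{1-s}}{\Gamma(s)^2}\int_0^1\sigma^{s-1}\Psi\,d\sigma.
\end{equation}

With $A=1-\sigma\rho(y)$, we have
\[\nabla_xD=2(Ax-y),\qquad |\nabla_xD|^2=4AD-4\sigma(1-\sigma)\rho(y)^2.\]
Writing $N=n/2$, it follows that
\[\begin{split}
\Delta_x\bigl(\rho(x)D^{-N}\bigr)={}&4N(1-2\sigma)\rho(y)D^{-N-1}\\
&-4N(N+1)\sigma(1-\sigma)\rho(x)\rho(y)^2D^{-N-2}.
\end{split}\]
The right hand side equals $-4\rho(x)^{-1}\partial_\sigma\bigl(\sigma(1-\sigma)\partial_\sigma D^{-N}\bigr)$. Hence
\[-\rho^2\Delta_x\Psi=4\,\partial_\sigma\bigl(\sigma(1-\sigma)\partial_\sigma\Psi\bigr).\]
Moreover, $\int_{\R^n}(1+|z|^2)^{-N-1}dz=\pi^N/\Gamma(N+1)$. The substitution $y=x+\sqrt\sigma\rho(x)z$ therefore shows that $-4\sigma\partial_\sigma\Psi\to h$ locally uniformly as $\sigma\to0$.

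Let $p_k(\sigma)=P_k(1-2\sigma)$, where $P_k$ is the Legendre polynomial. Then $(\sigma(1-\sigma)p_k')'=-k(k+1)p_k$, $p_k(0)=1$, and $\int_0^1p_k^2=1/(2k+1)$. Two integrations by parts in $\sigma$ show that $\int_0^1p_k\Psi\,d\sigma$ solves \eqref{mode}. So it equals $R_kh$.

Rodrigues' formula gives $\int_0^1\sigma^{\zeta-1}p_k\,d\sigma=(1-\zeta)_k/(\zeta)_{k+1}$ for ${\rm Re}\,\zeta>0$. By Parseval's identity, for ${\rm Re}\,\zeta>1/2$,
\[\int_0^1\sigma^{\zeta-1}\Psi\,d\sigma=\sum_{k\geq0}(2k+1)\frac{(1-\zeta)_k}{(\zeta)_{k+1}}R_kh.\]
The coefficients are $O(k^{1-2{\rm Re}\,\zeta})$ locally uniformly in $\zeta$, and $R_kh=O(k^{-2})$. Thus both sides are holomorphic for ${\rm Re}\,\zeta>0$, and we may take $\zeta=s$. With \eqref{TPsi}, this proves the formula for our $h$.

Since $G\geq0$, monotone convergence now gives $\rho^{1-s}G[\rho^{\varepsilon-1-s}]\leq C\rho^\varepsilon$ for each $\varepsilon\in(0,1)$. So both sides of the formula are bounded operators on every $X_\varepsilon$. To conclude, approximate $h\in X_\varepsilon$ by radial test functions in the norm $\|\cdot\|_{\varepsilon/2}$.
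\end{proof}

\subsection{Uniqueness from the center}

Let $V$ be admissible. We consider the pairs $(b,z)$, with $b\in\R$ and $\omega=\rho^{1-s}z\in X$, such that
\begin{equation}\label{large}
z=b\,\rho^{s-1}+G[Vz].
\end{equation}
Set $W=\rho^{2s}V$, which is nonincreasing and belongs to $X_s$. By Lemma \ref{series}, equation \eqref{large} reads
\begin{equation}\label{omega}
\omega=b+K\omega,\qquad K\omega:=\rho^{1-s}G[V\rho^{s-1}\omega]=\sum_{k\geq0}c_kR_k(W\omega).
\end{equation}
By \eqref{modeest}, the operator $K$ is compact on $X$. It maps bounded continuous radial functions in $B$ into $X_s$, so every such solution $\omega$ of \eqref{omega} lies in $X$.

\begin{prop}\label{key}
If $(b,z)$ solves \eqref{large} and $z(0)=0$, then $b=0$ and $z\equiv0$. Consequently, there is exactly one solution $(b,z)$ with $z(0)=1$.
\end{prop}

\begin{proof}
Let $h=W\omega$ and $v_k=R_kh$.

\emph{Step 1: $\omega$ has bounded variation.} Let $k\geq1$, let $g\in X$ be nonnegative and nonincreasing, and let $v=R_k(Wg)$. The maximum principle gives $0\leq v\leq W(0)g(0)/\mu_k$.

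We claim that $v$ is nonincreasing. Otherwise it has a local minimum at some $r_1\geq0$ and a local maximum at some $r_2\in(r_1,1)$, with $v(r_1)<v(r_2)$. Then \eqref{mode} gives
\[(Wg)(r_1)\leq\mu_kv(r_1)<\mu_kv(r_2)\leq(Wg)(r_2),\]
which is impossible.

Let $Y$ be the Banach space of those $g\in X$ with $\|g\|_Y=\sup|g|+{\rm Var}_{[0,1]}\,g<\infty$. By the claim and the Jordan decomposition,
\[\|R_k(Wg)\|_Y\leq 2W(0)\|g\|_Y/\mu_k.\]
Hence, for $j$ large, $K_j=\sum_{k>j}c_kR_k(W\,\cdot)$ has norm less than $1$ on both $X$ and $Y$. By \eqref{modeest}, $(I-K_j)\omega=b+\sum_{k\leq j}c_kv_k$ belongs to $Y$. The Neumann series shows that $\omega\in Y$, and so $h\in Y$.

\emph{Step 2: monotonicity.} Multiply the equation
\[-\rho^2v_k''-\frac{n-1}r\rho^2v_k'+\mu_kv_k=h\]
by $v_k'$ and integrate over $(0,1)$. By \eqref{modeest}, $\rho v_k'$ vanishes at both ends. Hence
\begin{equation}\label{neg}
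\int_0^1h\,v_k'\,dr=-\int_0^1\Bigl(2r\rho+\frac{n-1}r\rho^2\Bigr)(v_k')^2dr-\frac{\mu_k}2v_k(0)^2\leq0.
\end{equation}
On the other hand, $h(0)=h(1)=0$, and $\sum c_kv_k=\omega-b$ uniformly. Integrating by parts in Stieltjes integrals, and using $\omega(0)=W(1)=0$, we find
\[\sum_{k\geq0}c_k\int_0^1h\,v_k'\,dr=-\int_0^1(\omega-b)\,dh=\int_0^1W\omega\,d\omega=-\frac12\int_0^1\omega^2\,dW\geq0.\]
Since $c_k>0$, equality holds in \eqref{neg} for every $k$. Thus all the $v_k$ vanish, and $\omega\equiv b=\omega(0)=0$.

Finally, $(b,\omega)\mapsto(\omega(0),\,\omega-K\omega-b)$ is a compact perturbation of an isomorphism of $\R\times X$. We have shown that it is injective, so it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
For $t\geq0$, let $(b(t),\omega_t)$ be the solution of $\omega=b+tK\omega$ with $\omega(0)=1$. It depends smoothly on $t$, and $b(0)=1$.

If $b(t)=0$, then $\omega_t=tK\omega_t\in X_s$. Each further application of Lemma \ref{series} raises the exponent by $2s$, as long as it stays below $1$. Hence $\omega_t\in X_{1-s}$, and $\rho^{s-1}\omega_t$ is a bounded eigenfunction. Conversely, eigenfunctions are bounded and solve \eqref{large} with $b=0$ and potential $tV$. By Proposition \ref{key}, they are multiples of $\rho^{s-1}\omega_t$, and $b(t)=0$. So the eigenvalues are simple, and they are exactly the zeros of $b$.

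Let $w_k=\rho^{s-1}\omega_{t_k}$ and $\ell(g)=\int_BVw_k\rho^{s-1}g$ for $g\in X$. The symmetry of $G$ gives $\ell(t_kKg)=\ell(g)$. Differentiate $\omega_t=b(t)+tK\omega_t$ at $t=t_k$ and apply $\ell$. This yields
\[b'(t_k)\int_B\rho^{s-1}Vw_k=-\frac1{t_k}\int_BVw_k^2<0.\]
Thus all zeros of $b$ are simple. Since $b(0)=1$, the sign of $b'(t_k)$ is $(-1)^k$. Therefore $a[t_kVw_k]$, the boundary value of $w_k/\rho^s$, has sign $(-1)^{k-1}$.
\end{proof}

We record that the proof also gives
\begin{equation}\label{signb}
{\rm sign}\,b(1)=(-1)^{\#\{k\,:\,t_k<1\}}\qquad\textrm{whenever }b(1)\neq0.
\end{equation}

\subsection{The solution curve}

\begin{proof}[Proof of Theorem \ref{curve}]
Extend $f$ to a $C^1$ function on $\R$, and define on $\R\times X$ the $C^1$ map
\[\mathcal F(\lambda,u)=\bigl(u(0),\ u-\lambda G[f(u)]\bigr).\]
We claim that $D\mathcal F$ is invertible at every solution. It is Fredholm of index zero, so it suffices to prove injectivity.

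Let $V=\lambda f'(u)$ and $a=a[\lambda f(u)]>0$. Suppose that $(\dot\lambda,\dot u)$ solves the linearized equation
\[\dot u=G[V\dot u]+\frac{\dot\lambda}\lambda u.\]
Lemma \ref{dil} gives $x\cdot\nabla u=G[V\,x\cdot\nabla u]+2su-2sa\rho^{s-1}$. Hence
\begin{equation}\label{trade}
z=\dot u-\frac{\dot\lambda}{2s\lambda}\,x\cdot\nabla u\quad\textrm{solves \eqref{large} with}\quad b=\frac{a\dot\lambda}\lambda,
\end{equation}
and $z(0)=\dot u(0)$. If $\dot u(0)=0$, Proposition \ref{key} gives $b=0$ and $z\equiv0$. Thus $\dot\lambda=0$ and $\dot u=0$, which proves the claim.

Fix $\alpha>0$. For $\theta\in[0,1]$, the function $f_\theta=1-\theta+\theta f$ satisfies the hypotheses of the theorem. Let $S_\theta$ be the set of solutions for $f_\theta$ with $u(0)=\alpha$. By the claim and the implicit function theorem, each element of $S_\theta$ has a locally unique continuation in $\theta$. Positivity is preserved, because $u\geq c\rho^s$ and $G[F]/\rho^s$ depends continuously on $F\in L^\infty$.

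On $S_\theta$ we have $0\leq u\leq\alpha$ and $\gamma\lambda f_\theta(0)\leq\alpha\leq\gamma\lambda f_\theta(\alpha)$. Together with the $C^s$ estimate, this gives compactness on any interval $[0,\theta_0]$ on which $f_\theta(0)>0$. The cardinality of $S_\theta$ is constant on such an interval. It equals $1$, since $S_0=\{(\alpha/\gamma,\alpha\rho^s)\}$.

This covers all $\theta<1$, and also $\theta=1$ if $f(0)>0$. If $f(0)=0$, two distinct elements of $S_1$ would continue to two distinct elements of $S_\theta$ for $\theta<1$ close to $1$, which is impossible. The $C^1$ dependence on $\alpha$ follows from the inverse function theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LE}]
If $u$ is a solution, then $u/u(0)$ solves \eqref{eq} with $f(u)=u^p$ and $\lambda=u(0)^{p-1}$, and it equals $1$ at the origin. By Theorem \ref{curve}, both $u/u(0)$ and $u(0)$ are uniquely determined.
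\end{proof}

\subsection{The exponential nonlinearity}

From now on $n>2s$ and $f(u)=e^u$. Testing \eqref{eq} with the first Dirichlet eigenfunction and using $e^u\geq u$ shows that $\lambda^*<\infty$.

Let $V_\alpha=\lambda(\alpha)e^{u_\alpha}$, and let $t_k(\alpha)$ be the eigenvalues in Theorem \ref{hopf} for this potential. They are continuous in $\alpha$, since their reciprocals are the eigenvalues of $V_\alpha^{1/2}GV_\alpha^{1/2}$ on radial functions in $L^2(B)$. The radial Morse index is
\[m(\alpha)=\#\{k:t_k(\alpha)<1\}.\]
Equivalently, it is the largest dimension of a space of radial functions in $H^s(\R^n)$, vanishing outside $B$, on which $[\xi]^2-\int V_\alpha\xi^2$ is negative definite.

In place of the phase plane of \cite{JL} we use the planar curve
\[P(\alpha)=(\lambda(\alpha),a(\alpha)),\qquad a(\alpha)=a[V_\alpha].\]

\begin{lem}\label{spiral}
The curve $P$ is injective and $P'\neq0$. There is a continuous argument $\vartheta(\alpha)$ of $P'(\alpha)$ with
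\[m(\alpha)\pi-\frac\pi2<\vartheta(\alpha)\leq m(\alpha)\pi+\frac\pi2,\]
and equality holds exactly when $1$ is an eigenvalue.
\end{lem}

\begin{proof}
Suppose that $P(\alpha)=P(\beta)$, and let $w=u_\alpha-u_\beta$. Then $w=G[Vw]$ with the admissible potential $V=\lambda\int_0^1e^{\theta u_\alpha+(1-\theta)u_\beta}d\theta$, and $a[Vw]=0$. By Theorem \ref{hopf}, $w\equiv0$. Thus $\alpha=\beta$.

Next apply \eqref{trade} with $\dot\lambda=\lambda'(\alpha)$ and $\dot u=\partial_\alpha u_\alpha$, so that $z(0)=1$. It shows that $\lambda'$ has the sign of $b(1)$. If $1$ is not an eigenvalue, this sign is $(-1)^m$ by \eqref{signb}. Otherwise $t_{m+1}=1$, $\lambda'=0$ and $\dot u=w_{m+1}$. Then $a'=a[V_\alpha w_{m+1}]$ has sign $(-1)^m$, by Theorem \ref{hopf}. In both cases $P'$ has a unique argument $\vartheta$ in the stated interval.

It remains to check continuity. Near a point with $\lambda'\neq0$, the index $m$ is constant. Near a point with $\lambda'=0$ and index $m_0$, it takes only the values $m_0$ and $m_0+1$, because the eigenvalues are simple. There $\vartheta$ stays in an interval of length $2\pi$ centered at its value at the point. In both cases $\vartheta$ is continuous.
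\end{proof}

That a diverging Morse index produces turning points is an idea of Dancer \cite{D}. For entire solutions, the condition $\Lambda>H$ was shown to force infinite index in \cite{HY}. Here we argue directly in the ball.

\begin{proof}[Proof of Theorem \ref{gelfand}(a)]
\emph{Step 1: $m(\alpha)\to\infty$.} Suppose that $m(\alpha)\leq m_0$ along a sequence $\alpha\to\infty$. Below, constants do not depend on $\alpha$ in this sequence.

Fix a space of radial functions in $C_c^\infty(B)$ of dimension $m_0+1$, and $C_0$ such that $[\xi]^2<C_0\int\xi^2$ for its nonzero elements. If $V_\alpha(r)\geq C_0r^{-2s}$ for some $r$, then $V_\alpha\geq C_0r^{-2s}$ in all of $B_r$. Rescaling the space to $B_r$ would give $m(\alpha)>m_0$. Hence
\[Q(t):=e^{-2st}V_\alpha(e^{-t})\leq C_0\qquad\textrm{for }t\geq0.\]

The Green function is bounded by the Riesz kernel, so
\[\alpha=u_\alpha(0)\leq\frac{\Gamma(\frac n2-s)}{4^s\pi^{n/2}\Gamma(s)}\int_B\frac{V_\alpha(y)}{|y|^{n-2s}}\,dy=\frac{2s}\Lambda\int_0^\infty Q\,dt.\]
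Let $T=\alpha/(2s)$. Since $Q(t)\leq\lambda^*e^{-2s(t-T)}$, we deduce that $\int_0^TQ\geq\Lambda T-C$.

Choose $\Lambda'\in(H,\Lambda)$ and a radial $\varphi\in C_c^\infty(B\backslash\{0\})$ with $\int\varphi^2|x|^{-2s}=1$ and $[\varphi]^2<\Lambda'$. For $\tau\geq0$, let $\varphi_\tau(x)=e^{(n-2s)\tau/2}\varphi(e^\tau x)$, so that $[\varphi_\tau]=[\varphi]$. The function $q(\tau)=\int V_\alpha\varphi_\tau^2$ is the average of $Q(\tau+\cdot)$ against a fixed compactly supported probability density on $[0,\infty)$. Thus
\[q\leq C_0,\qquad \int_0^Tq\,d\tau\geq\Lambda T-C.\]
It follows that the measure of $\{\tau\in[0,T]:q(\tau)\geq\Lambda'\}$ tends to infinity.

We can therefore pick $m_0+1$ points in this set whose mutual distances tend to infinity. The corresponding functions $\varphi_\tau$ have disjoint supports, and their mutual scalar products in $\dot H^s$ tend to zero. So $[\xi]^2-\int V_\alpha\xi^2$ is eventually negative definite on their span, a contradiction.

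By Lemma \ref{spiral}, $\vartheta(\alpha)\to\infty$. Hence $\lambda'=|P'|\cos\vartheta$ changes sign infinitely many times.

\emph{Step 2: infinitely many solutions.} Suppose that the bounded function $\lambda(\alpha)$ takes each value only finitely many times. By the intermediate value theorem it has a limit $\bar\lambda$. Moreover, $\lambda-\bar\lambda$ has a strict fixed sign on some half-line $[\alpha_*,\infty)$.

Let $\alpha_0$ maximize $|\lambda-\bar\lambda|$ on this half-line. There are arbitrarily large $\alpha_1$ such that the minimum of $|\lambda-\bar\lambda|$ on $[\alpha_0,\alpha_1]$ is attained at $\alpha_1$. On such an interval, $\lambda$ stays between $\lambda(\alpha_0)$ and $\lambda(\alpha_1)$.

We now use the secant argument from H.~Hopf's proof of the theorem of turning tangents. On the triangle $\alpha_0\leq\beta\leq\alpha\leq\alpha_1$, consider
\[\frac{P(\alpha)-P(\beta)}{\alpha-\beta},\]
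extended by $P'$ on the diagonal. This map is continuous, and it never vanishes by Lemma \ref{spiral}. So it has a continuous argument extending $\vartheta$. On each of the sides $\beta=\alpha_0$ and $\alpha=\alpha_1$ its first component does not change sign, so the argument varies by at most $\pi$. Hence $|\vartheta(\alpha_1)-\vartheta(\alpha_0)|\leq2\pi$, contradicting $\vartheta\to\infty$.
\end{proof}

For part (b) we use a planar crossing argument in the extension, of the kind employed in \cite{FL,FLS} for second eigenfunctions.

\begin{proof}[Proof of Theorem \ref{gelfand}(b)]
We claim that
\begin{equation}\label{claim}
t_1(\alpha)\geq1\quad\Longrightarrow\quad V_\alpha\leq\Lambda|x|^{-2s}\ \textrm{ in }B.
\end{equation}
Assume this for a moment. If $t_1(\alpha)=1$, then since $V_\alpha$ is bounded and $w_1(0)=1$,
\[[w_1]^2=\int V_\alpha w_1^2<H\int|x|^{-2s}w_1^2,\]
contradicting Hardy's inequality. So $t_1(\alpha)\neq1$ for all $\alpha$. As $\alpha\to0$ we have $\lambda(\alpha)\leq\alpha/\gamma\to0$, and thus $t_1(\alpha)\to\infty$. By continuity $t_1(\alpha)>1$ for all $\alpha$, and Lemma \ref{spiral} gives $\lambda'>0$. The count of solutions then follows from Theorem \ref{curve}.

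To prove \eqref{claim}, write $\lambda$, $u$, $V$ for $\lambda(\alpha)$, $u_\alpha$, $V_\alpha$. Define in $\R^n$
\[\phi=\log(\Lambda/\lambda)-2s\log|x|-u.\]
In $B$ we have $V=\Lambda|x|^{-2s}e^{-\phi}$ and $(-\Delta)^s\phi=g:=\Lambda|x|^{-2s}-V$. Therefore
\begin{equation}\label{two}
g\phi<\Lambda|x|^{-2s}\phi^2\ \textrm{ where }\phi>0,\qquad g\phi<V\phi^2\ \textrm{ where }\phi<0.
\end{equation}

Let $\Phi(x,\eta)$, $\eta\geq0$, be the Caffarelli--Silvestre extension of $\phi$ \cite{CS}, given by the Poisson integral. By scaling, $\Phi+2s\log|(x,\eta)|$ is bounded. Thus $\Phi$ is continuous away from the origin, tends to $+\infty$ at the origin, and tends to $-\infty$ at infinity.

Since $n>2s$, scaling also shows that $\eta^{1-2s}|\nabla\Phi|^2$ is locally integrable and that the origin is removable in the weak formulation. So there is a constant $d_s>0$ with the following property. If $\Xi$ has compact support and finite weighted energy, and its trace $\xi$ vanishes outside $B$, then
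\begin{equation}\label{ext}
d_s\int\eta^{1-2s}\nabla\Phi\cdot\nabla\Xi=\int_Bg\,\xi,\qquad [\xi]^2\leq d_s\int\eta^{1-2s}|\nabla\Xi|^2.
\end{equation}

Regard $\Phi$ as a function on the closed quadrant $\{r\geq0,\ \eta\geq0\}$, with $\Phi(0,0)=+\infty$. Let $E=\{(r,0):r\geq1\}$. We show that every component $\mathcal O$ of $\{\Phi>0\}$ or $\{\Phi<0\}$ that meets $\{\eta=0\}$ also meets $E$.

If not, then $\mathcal O$ is bounded, because $\Phi<0$ on a connected neighborhood of infinity that meets $E$. We may then take $\Xi=\Phi\,\chi_{\mathcal O}$ in \eqref{ext}. Its trace $\xi$ is radial and not identically zero, and $[\xi]^2\leq\int_Bg\xi$. If $\Phi>0$ in $\mathcal O$, then \eqref{two} gives $[\xi]^2<\Lambda\int|x|^{-2s}\xi^2$, which contradicts $\Lambda\leq H$. If $\Phi<0$ in $\mathcal O$, it gives $[\xi]^2<\int V\xi^2$, which contradicts $t_1\geq1$.

Suppose finally that $\phi(r_0)<0$ for some $r_0\in(0,1)$. There is a path in $\{\Phi>0\}$ from the origin to a point $(r_1,0)\in E$. There is also a path in $\{\Phi<0\}$ from $(r_0,0)$ to a point $(r_2,0)\in E$. Since $\phi$ is decreasing for $r\geq1$, we have $0<r_0<r_1<r_2$. Two paths in a closed half-plane with interlacing endpoints on its boundary must intersect, a contradiction. Hence $\phi\geq0$ in $B$, which is \eqref{claim}.
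\end{proof}

\end{document}
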